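# A PTAS for Weighted Geometric Set Cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time approximation scheme (PTAS) for minimum-weight set cover in every set system whose subfamilies have efficiently computable planar, or minor-free, supports. The scheme extends to prize-collecting cover, partial cover and budgeted maximum coverage. It yields PTASs for weighted cover and hitting set with arbitrary disks, pseudodisks and halfspaces in $\mathbb R^3$, for weighted domination in disk graphs, and for weighted terrain guarding. It also yields PTASs for weighted distance domination and non-uniform facility location in minor-free graphs.

## 1. Introduction

Mustafa and Ray [1] showed that local search gives a PTAS for many *unweighted* geometric covering problems. Chaplick, De, Ravsky and Spoerhase [2] extended their method to maximum coverage. Raman and Ray [3] extended it to all non-piercing regions by constructing planar supports.

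With weights, bounded swaps fail, because one heavy set may have to be exchanged for arbitrarily many light ones. Mustafa, Raman and Ray [4] obtained quasi-polynomial schemes (QPTASs) for weighted pseudodisks and halfspaces in $\mathbb R^3$. PTASs are known for unit squares [5] and unit disks [6]. For disks of arbitrary radii, the best polynomial-time guarantee has remained a constant factor (see [9, Table 1]).

To our knowledge, the best previous results are as follows. We obtain a PTAS for every row.

| Problem | Previous results |
|---|---|
| Weighted cover by disks, pseudodisks, halfspaces in $\mathbb R^3$ | $O(1)$ [7, 8]; QPTAS [4] |
| Weighted hitting set for disks | $O(1)$ [8] |
| Weighted partial cover by disks | $O(1)$ [10] |
| Budgeted maximum coverage by disks, pseudodisks, halfspaces in $\mathbb R^3$ | $1-1/e+\Omega(1)$ [9] |
| Weighted terrain guarding | $O(1)$ [11] |
| Weighted distance domination in minor-free graphs, unbounded radius | for planar graphs, $O(1)$ [12] and a QPTAS [13] |
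| Facility location in minor-free graphs | PTAS for uniform opening costs [14] or planar graphs [15] |

### Results

A set system consists of a finite set $E$ of *elements* and a family $V$ of subsets of $E$, called *objects*. Objects have nonnegative weights $w$. Let $n=|E|+|V|$.

A *support* of $U\subseteq V$ is a graph on $U$ in which, for each element $e$, the objects containing $e$ induce a connected or empty subgraph. Fix $h\ge3$. The system is **$h$-supported** if every $U\subseteq V$ has a $K_h$-minor-free support that can be computed in polynomial time. This property survives deleting objects and elements. All implicit constants may depend on $h$.

**Theorem 1.** For $h$-supported systems and $0<\varepsilon\le1/2$, there are randomized algorithms with the following guarantees.

- **(a) Set cover.** A $(1+\varepsilon)$-approximation, also when elements may be left uncovered at given penalties.
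- **(b) Partial cover.** A $(1+\varepsilon)$-approximation for the minimum weight of a subfamily that leaves total profit at most $L$ uncovered. Element profits are nonnegative integers given in unary.
- **(c) Budgeted maximum coverage.** A $(1-\varepsilon)$-approximation for the maximum profit covered within a weight budget. Profits are arbitrary nonnegative numbers.

The output is always feasible and meets the guarantee with probability at least $1/2$. The expected time is $n^{(1/\varepsilon)^{O(1)}}$ times a polynomial in the input length.

**Theorem 2.** All objectives in Theorem 1 admit randomized PTASs in the following settings.

1. Covering points by regions, hitting regions by points, and domination in intersection graphs of regions, for non-piercing regions in the plane. These include disks and pseudodisks.
2. Covering and hitting for points and halfspaces in $\mathbb R^3$.
3. Guarding finitely many points of a 1.5D terrain from a finite set of weighted guards.
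4. Covering vertices by weighted balls of arbitrary radii in a $K_h$-minor-free graph with positive edge lengths.

Uncapacitated facility location in $K_h$-minor-free graphs also admits a randomized PTAS. Opening costs are arbitrary, and each client's connection cost may be any nonnegative nondecreasing function of distance.

Our hypothesis is stronger than the exchange-graph hypothesis of [1, 2]. We make no claim under that weaker hypothesis, or about packing problems.

### Method

We process the weights from light to heavy, one factor of two at a time. For each scale we build a polynomial-size *menu* of partitions of the elements, without knowing the optimum.

Some partition in the menu has three properties. It needs only a few auxiliary objects to be bought. It rarely splits a light object. Each of its connected pieces interacts with only a constant number of heavy optimal objects. Sections 2–4 construct the menu.

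The partitions at different scales are not nested. Section 5 connects them by restricting solutions from one scale to the pieces of the next. A piece therefore needs no record of other scales, which keeps the number of subproblems polynomial.

**Notation.** Write $V(Y)$ for the objects meeting $Y\subseteq E$. For $Z\subseteq V$, write $Y-Z=Y\setminus\bigcup Z$. Logarithms are binary. We assume $n\ge1/\varepsilon$, since otherwise brute force suffices. We use Mader's theorem: for some constant $\alpha\ge1$, every $K_h$-minor-free graph on $m$ vertices has at most $\alpha m$ edges.

## 2. A metric for one scale

Throughout Sections 2–4, the system is $h$-supported and has size at most $n$. All weights lie in $[n^{-3},1]$, and every element belongs to some object.

Give object $v$ the *length*
$$\ell(v)=\bigl(1+\log(1/w(v))\bigr)^{-2}\le1 .$$
For $Y\subseteq E$, consider the bipartite incidence graph between $Y$ and $V$. The length of a path is the total length of its objects. Let $d_Y$ be the resulting distance on $Y$, possibly infinite. Diameters of subsets of $Y$ are measured in this ambient distance.

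Two element sets are *separated* if no object meets both. A function $\nu:2^E\to\mathbb Z_{\ge0}$ is *superadditive* if it is monotone, $\nu(\emptyset)=0$, and $\nu(A\cup B)\ge\nu(A)+\nu(B)$ for separated $A,B$.

The first lemma is a variant of the Klein–Plotkin–Rao decomposition [16]. Closely related statements for region intersection graphs are known [17, 18]. We prove the form we need.

**Lemma 3.** Given $Y$ and an integer $r\ge1$, we can partition $Y$ in polynomial time into blocks of $d_Y$-diameter $O(r)$, coloured with $q=2^h$ colours, so that distinct blocks of one colour are at distance greater than $r$.

*Proof.* Join objects $u,v$ that share an element of $Y$ by an edge of length $(\ell(u)+\ell(v))/2$, and let $\rho$ be the resulting distance on $V$. Take a $K_h$-minor-free support of $V$ and keep only the edges whose ends share an element of $Y$. The result $G$ is still a support for the elements of $Y$.

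Call a walk in $G$ *short* if it lies in a $\rho$-ball of radius 2. Single edges are short, and so are subwalks of short walks. For an induced subgraph $H$, let $\delta_H(u,v)$ be the least number of short walks in $H$ whose concatenation joins $u$ to $v$. This is computable in polynomial time.

For $e,e'\in Y$ and objects $u\ni e$, $u'\ni e'$, we have
$$d_Y(e,e')\le4\delta_G(u,u')+1,\qquad d_Y(e,e')\le r\ \Rightarrow\ \delta_G(u,u')\le r+1. \tag{1}$$
The first inequality follows from $\rho\le4\delta_G$. For the second, follow a shortest $e$–$e'$ path, moving within the connected graph $G[V(\{x\})]$ at each element $x$. Group the elements by the integer part of their distance from $e$. Each group contributes one short walk.

Put $\Delta_i=2^i(r+1)$ and fix an order on $V$. For each vertex $u$, let $H_1(u)$ be its component in $G$. For $i=1,\dots,h$, do the following.

- Let $f_i$ be the $\delta_{H_i(u)}$-distance from the first vertex of $H_i(u)$, its *root*.
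- Put $k_i(u)=\lfloor f_i(u)/\Delta_i\rfloor$.
- Let $H_{i+1}(u)$ be the component containing $u$ of the subgraph of $H_i(u)$ induced by
$$(k_i(u)-1)\Delta_i\le f_i<(k_i(u)+2)\Delta_i .$$

The construction has the following property.

> $(*)$ A walk from $u$ in $H_i(u)$ made of at most $\Delta_i$ short walks lies in $H_{i+1}(u)$, and hence in $H_{h+1}(u)$.

Colour $u$ by the parities of $k_1(u),\dots,k_h(u)$. Link equally coloured vertices at $\delta_G$-distance at most $\Delta_0$, and call the components of this relation *classes*. Linked vertices have the same $H_i$ and $k_i$ for all $i$. This follows by induction from $(*)$: their values of $k_i$ differ by at most one and have equal parity.

We show that each class has $\delta_G$-diameter $O(r)$. This is immediate if some $k_i\le1$. Otherwise, the sets
$$S_i=\{x\in H_i:f_i(x)<(k_i-1)\Delta_i\}$$
are nonempty and connected. Each $S_i$ avoids $H_{i+1}$, so they are pairwise disjoint.

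For $u$ in the class, follow a shortest walk from $u$ to the root of $H_i$, stopping just before it first enters $S_i$. This initial part uses at most $2\Delta_i$ short walks and lies in $H_{i+1}$. By $(*)$, it lies in $H_{h+1}$. The union $T(u)$ of these $h$ initial parts is connected, avoids every $S_i$, and is adjacent to every $S_i$. It lies within distance $2\Delta_h$ of $u$.

If $h$ vertices of the class were pairwise more than $4\Delta_h$ apart, their sets $T(u)$ and the sets $S_i$ would form a $K_{h,h}$ minor, and hence a $K_h$ minor. So fewer than $h$ balls of radius $4\Delta_h$ cover the class. Since the class is linked by steps of length at most $\Delta_0$, its diameter is $O(r)$.

Finally, assign each element to an object containing it. Take the preimages of the classes as blocks and apply (1). ∎

**Lemma 4.** Given $Y$ and an integer $r\ge1$, we can sample in polynomial time a partition $\mathcal P$ of $Y$ into parts of $d_Y$-diameter $O(r)$ such that, for every object $v$ and every superadditive $\nu$,
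$$\mathbb E\,\#\{P\in\mathcal P:P\cap v\ne\emptyset\}\le1+\frac{\ell(v)}r,\qquad \mathbb E\sum_{P\in\mathcal P}\nu(P)\le\Bigl(1+\frac1r\Bigr)\nu(Y).$$

*Proof.* Put $s=2qr$ and apply Lemma 3 with parameter $2s+1$. For each colour in turn, choose $t\in[0,s]$ uniformly. For each block of that colour, the unassigned elements within distance $t$ of it form a part. Parts created in one round are at distance greater than 1, so they are separated.

Consider one round. Let $W$ be the unassigned set, and let $W_t$ be its subset within distance $t$ of the current colour class. The number of sets meeting $v$, counting the parts and the unassigned set, grows by at most one. It grows only if $v$ meets both $W_t$ and $W\setminus W_t$, which has probability at most $\ell(v)/s$. Summing over the $q$ rounds proves the first bound.

The sets $W_{t-1}$ and $W\setminus W_t$ are separated. Hence the sum of $\nu$ over the new parts and $W\setminus W_t$ is at most
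$$\nu(W_t)+\nu(W)-\nu(W_{t-1}).$$
Integrating over $t$ bounds its expectation by $(1+1/s)\nu(W)$. Finally, $(1+1/s)^q\le1+1/r$. ∎

## 3. Cheap objects make all balls small

Buying a family $Z$ removes the elements it covers and can increase the remaining distances. The next lemma shows that a purchase whose weight is independent of $n$ breaks up every large ball.

**Lemma 5.** Given $Y$, an integer $R\ge1$, and a probability measure $\mu$ on $Y\cup V$, we can find in expected time $(nR)^{O(1)}$ a family $Z$ with $w(Z)\le(2R)^{O(1)}$ such that
$$\mu(B\cup V(B))\le1/4 \tag{2}$$
for every ball $B$ of radius $R$ in $d_{Y-Z}$.

We show that repeated failure would produce a forbidden minor.

A *chain* is a path with at least one edge in the incidence graph. An object *hits* a chain if it contains one of the chain's elements. Two chains *touch* if an object on one hits the other. In particular, chains with a common vertex touch.

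Let $K_h^*$ be the bipartite graph obtained from $K_h$ by replacing each edge with a path of four edges.

**Lemma 6.** There are no chains $P_f$, indexed by the edges of $K_h^*$, such that for $f\ne g$ the chains $P_f,P_g$ touch exactly when $f,g$ share an endpoint.

*Proof.* Take a $K_h$-minor-free support of all objects on these chains. Let $C_f$ consist of those objects that hit $P_f$. It is connected in the support, because consecutive elements of $P_f$ share an object.

If $f,g$ share an endpoint, then $C_f\cap C_g\neq\emptyset$. Conversely, an object in $C_f\cap C_g$ lies on a chain that equals or touches each of $P_f,P_g$. Thus $C_f\cap C_g=\emptyset$ whenever $f,g$ are at distance at least three in the line graph.

For each original vertex $a$, let $B_a$ be the union of $C_f$ over the edges at $a$. These sets are connected and pairwise disjoint. For each original edge $ab$, take the union of $C_f$ over its two middle edges. This set is connected and meets $B_a$ and $B_b$. It avoids every other $B_c$ and the corresponding set of every other original edge. We obtain a $K_h$ minor, a contradiction. ∎

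*Proof of Lemma 5.* Put $\Lambda=2R+2$. A *flow* is a distribution $\pi$ on triples $(s,t,P)$ such that:

- $P$ is a chain of length at most $\Lambda$, with elements in $Y$, that contains the vertices $s$ and $t$;
- each pair $(s,t)$ has probability at most $16\mu(s)\mu(t)$.

A flow *avoids* $Z$ if no object of $Z$ hits any of its chains. An average of flows is a flow.

If a ball $B$ violates (2), we obtain a flow avoiding $Z$. Draw $s,t$ independently from $\mu$ conditioned on $B\cup V(B)$, and join them by a shortest path in the incidence graph of $Y-Z$. If $s=t$, use any edge at $s$ in that graph.

**Windows.** For a sufficiently large integer constant $\kappa$, set
$$b_0=\Lambda,\qquad b_1=\kappa\Lambda^2,\qquad b_{i+1}=b_i^{22}\quad(i\ge1).$$
Partition the objects into *windows*
$$W_i=\{v:\Lambda/b_i<\ell(v)\le\Lambda/b_{i-1}\},\qquad i=1,\dots,m,$$
where $W_m$ is the last nonempty one. A chain of length at most $\Lambda$ has fewer than $b_i$ objects in $W_1\cup\dots\cup W_i$.

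A flow is *$i$-spread* if, for every $j\ge i$, each object of $W_j$ hits its random chain $P$ with probability at most $b_j^{-2}$. For such a flow and any fixed chain $P'$ of length at most $\Lambda$,
$$\Pr[\text{an object of }P'\text{ in a window }j\ge i\text{ hits }P]\le\sum_{j\ge i}b_j^{-1}\le2/b_i. \tag{3}$$

**There is no 1-spread flow.** Suppose that $\pi$ is one. Let $A,A'$ be the sides of $K_h^*$, and draw $x_a\sim\mu$ independently for all vertices $a$. Given these draws, independently assign to each edge $aa'$ the chain $P$ with probability
$$\frac{\pi(x_a,x_{a'},P)}{16\mu(x_a)\mu(x_{a'})},$$
and assign nothing with the remaining probability.

The conditional probability $g(x_a,x_{a'})\in[0,1]$ of receiving a chain has mean $1/16$. By two applications of Jensen's inequality, all edges receive chains with probability at least
$$\mathbb E\prod_{(a,a')\in A\times A'}g(x_a,x_{a'})\ge16^{-|A||A'|}.$$

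Disjoint edges have independent outcomes, and each chain is assigned to a given edge with probability at most its probability under $\pi$. By (3), two disjoint edges receive touching chains with probability at most $4/b_1$. For large $\kappa$, some outcome therefore assigns chains to all edges with no touching between disjoint edges. Chains of adjacent edges share a vertex. This contradicts Lemma 6.

**The procedure.** We define $\mathrm{Spread}(i,Z)$. It either *halts* the entire computation with a family satisfying (2), or returns an $i$-spread flow avoiding $Z$.

For $i=m+1$, test (2). Halt with $Z$ if it holds, and otherwise return the flow described above.

For $i\le m$, pass directly to $i+1$ if $W_i$ is empty. Otherwise, write $b=b_i$ and give every object of $W_i$ score 1. Repeat the following trial until $T=\lceil2b^2\log n\rceil$ flows have been accepted.

1. Let $y$ be the distribution on $W_i$ proportional to the scores. Draw a sample $S$ of $N=b^7$ independent objects from $y$.
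2. Call $\mathrm{Spread}(i+1,Z\cup S)$. If it returns a flow, let $p(v)$ be the probability that $v$ hits its chain.
3. If $\sum_v y(v)p(v)\le b^{-2}/4$, accept the flow and multiply each score by $1+p(v)$.

Return the average of the accepted flows.

This average is $(i+1)$-spread. Let $p_1,\dots,p_T$ be the hitting probabilities of the accepted flows. Comparing the score of $v\in W_i$ with the total score gives
$$2^{\sum_t p_t(v)}\le n(1+b^{-2}/4)^T.$$
Hence $\sum_t p_t(v)\le Tb^{-2}$, so the average is $i$-spread.

**Each trial halts or is accepted with probability at least $1/2$.** Fix $y$. Run steps 1 and 2, and draw a chain $P$ from the returned flow. Deleting its objects in windows $1,\dots,i$ leaves at most $b$ subpaths. Let $\sigma$ be the subpath hit by the largest $y$-mass, and let $\tau$ be that mass. If the call halts, set $\tau=0$ and $p=0$. Then
$$\mathbb E\sum_v y(v)p(v)\le b\,\mathbb E\tau. \tag{4}$$

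To bound $\tau$, draw $u_1,\dots,u_{N+2}$ independently from $y$. For each of the $M=\binom{N+2}2$ index pairs $\{a,c\}$, run this experiment with the other $N$ objects as the sample, using fresh internal randomness. Call the resulting subpath $\sigma_{ac}$, if there is one.

Call the pair *good* if both $u_a$ and $u_c$ hit $\sigma_{ac}$. These two objects are independent of $\sigma_{ac}$, so the expected number of good pairs is $M\,\mathbb E\tau^2$.

No sample with another index hits $\sigma_{ac}$. Thus the objects of a good pair occur nowhere else in the sample. In particular, at most $N+2$ good pairs have $u_a=u_c$. Discard these.

Also discard every pair whose subpath is hit by an object on another pair's subpath. Conditional on the samples, the experiments are independent. By (3), this discards at most $2M^2/b^{22}$ pairs in expectation.

Take a $K_h$-minor-free support of the sampled objects together with the objects on the subpaths of the remaining good pairs. For such a pair, the objects of this family hitting $\sigma_{ac}$ are exactly $u_a$, $u_c$ and the objects on $\sigma_{ac}$. They induce a connected subgraph. The subpaths have pairwise disjoint object sets, none of which meets $W_i$.

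The remaining good pairs are therefore the distinct edges of a minor of the support, so there are at most $\alpha(N+2)$ of them. Consequently
$$M\,\mathbb E\tau^2\le(\alpha+1)(N+2)+2M^2b^{-22}.$$
This gives $\mathbb E\tau^2=O(b^{-7})$. The right side of (4) is thus $O(b^{-5/2})$, which is at most $b^{-2}/8$ for large $\kappa$. Markov's inequality proves the claim.

**Weight and time.** Since no 1-spread flow exists, $\mathrm{Spread}(1,\emptyset)$ halts with a family $Z$ satisfying (2). This family consists of at most one sample from each window.

The first window contributes weight at most $b_1^7$. For $i\ge2$, put $x=b_{i-1}\ge\Lambda^2$. Objects of $W_i$ have length at most $x^{-1/2}$, and hence weight at most $2^{1-x^{1/4}}$. The sample from $W_i$ therefore weighs at most $x^{154}\,2^{1-x^{1/4}}$. This expression has a finite sum over all positive integers $x$, so $w(Z)\le b_1^7+O(1)$.

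A call at depth $i$ makes $O(b_i^2\log n)$ recursive calls in expectation. All lengths are $\Omega(\log^{-2}n)$, so $m=O(1+\log\log n)$ and $\prod_i b_i\le(\Lambda\log n)^{O(1)}$. The expected time, and the support size of every flow, is therefore $(nR)^{O(1)}$. ∎

## 4. A polynomial-size menu of partitions

We next list a few cheap purchases, one of which works for any *unknown* family of pairwise non-separated sets.

**Lemma 7.** Given a nonempty $Y$ and integers $D\ge1$, $Q\ge2$, we can compute in expected time $(nDQ)^{O(1)}$ a list of at most $2Q^{h+1}$ families $Z$, each of weight at most $(2D)^{O(1)}$, with the following property.

Call a set *$Z$-narrow* if it lies in $Y-Z$ and has $d_{Y-Z}$-diameter at most $D$. Let $\mathcal M$ be any collection of nonempty subsets of $Y$, no two of which are separated. Then for some listed $Z$, every $Z$-narrow member of $\mathcal M$ has size at most $|Y|/Q$.

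*Proof.* We generate a tree of states $(Z,B)$, starting from $(\emptyset,Y)$. A state is processed if $|B|>|Y|/Q$.

To process it, let $\mu$ be the average of the uniform distribution on $B$ and the weight-proportional distribution on $Z$. If $Z$ is empty, use only the former. Apply Lemma 5 to $Y$ and $\mu$ with a sufficiently large $R=O(D)$. This gives a family $Z'$ of weight at most $\omega=(2D)^{O(1)}$. Add $Z\cup Z'$ to the list.

Apply Lemma 3 to $Y-Z'$ with parameter $6D+2$, and enlarge each block by radius $3D+1$. The resulting sets $U$ have diameter at most $R$. Each element lies in at most $q$ of them, and each ball of radius $3D+1$ lies in one of them. For each $U$, create the child state
$$(Z_U,B_U)=\bigl(Z'\cup(Z\cap V(U)),\ B\cap U\bigr).$$

By (2), $|B_U|\le|B|/2$ and $w(Z_U)\le\omega+w(Z)/2$. So all listed families weigh at most $3\omega$, and processed states have depth less than $\log Q$. The sets $B$ at depth $t$ have total size at most $q^t|Y|$, so at most $Qq^t$ states are processed there. This proves the bound on the list.

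Now fix $\mathcal M$. Call $(Z,B)$ *valid* if $B$ contains every $Z$-narrow member of $\mathcal M$. The root is valid. Consider a valid processed state. If no member is $(Z\cup Z')$-narrow, we are done. Otherwise, choose such a member $M_0$, an element $e_0\in M_0$, and a set $U$ containing the $d_{Y-Z'}$-ball of radius $3D+1$ about $e_0$.

We claim that $(Z_U,B_U)$ is valid. Let $M\in\mathcal M$ be $Z_U$-narrow. Some object meets both $M$ and $M_0$, so $M$ lies within distance $2D+1$ of $e_0$ in $d_{Y-Z'}$. Hence all elements on the paths witnessing its narrowness lie in $U$. These elements avoid $Z_U$, which includes every object of $Z$ meeting $U$. They therefore avoid $Z$. So $M$ is $Z$-narrow, and $M\subseteq B\cap U$.

If $|B_U|\le|Y|/Q$, then $Z\cup Z'$ works, because $(Z\cup Z')$-narrow sets are $Z_U$-narrow. Otherwise, the child is a valid processed state and we repeat the argument. ∎

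A **menu** is a rooted tree whose nodes carry element sets, with $E$ at the root. An internal node with set $Y$ offers several *options*. Each option consists of a *purchase* $Z\subseteq V$ and a group of children whose sets partition $Y-Z$.

A **selection** chooses one option at the root and continues recursively at all children of that option. Its leaves are disjoint, and its purchases cover every element outside them.

**Proposition 8.** In expected polynomial time we can sample a menu of size $n^{O(1)}$ with the following property. For every superadditive $\nu$ with $\nu(E)\le n$, there is a selection, depending only on $\nu$ and the menu, such that:

1. every selected leaf $Y$ has $\nu(Y)=0$;
2. each object $v$ meets at most $1+\varepsilon\ell(v)$ selected leaves in expectation;
3. the selected purchases have expected total weight at most $\Gamma\nu(E)$, where $1\le\Gamma=(1/\varepsilon)^{O(1)}$.

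*Proof.* Nodes are labelled $(Y,k)$. The root has $k=k_0=\lceil\log(n+1)\rceil$, and nodes with $k=0$ are leaves. Put
$$Q_k=\lceil n^{1/k^2}\rceil,\qquad r_k=\lceil8k^4/\varepsilon\rceil.$$
Let $D_k=O(r_k)$ be an integer bound on the diameters in Lemma 4 with parameter $r_k$. A node with $k\ge1$ has the following options.

- **Skip.** Buy nothing, and use the single child $(Y,k-1)$.
- **Cut,** once for each $Z$ listed by Lemma 7 for $Y,D_k,Q_k$. Buy $Z$ and partition $Y-Z$ by Lemma 4, with parameter $r_k$ and fresh randomness. A part $Y'$ becomes the child $(Y',k)$ if $|Y'|\le|Y|/Q_k$, and $(Y',k-1)$ otherwise.

*Size.* A node has at most $Q_k^{h+3}$ options. Consider the product of the values $Q_k$ along a path from the root. Steps that retain $k$ contribute at most $n$, because each divides the set size by at least $Q_k$. Steps that decrease $k$ contribute at most
$$\prod_{k\le k_0}2n^{1/k^2}=O(n^3).$$

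Fix an element and descend by uniformly random options, following the child that contains it whenever there is one. Every node containing the element is reached with probability at least $n^{-O(1)}$. The depth is $O(\log n)$, so there are $n^{O(1)}$ such nodes.

*Selection.* We maintain $\nu(Y)<2^k$, which gives property 1. If $\nu(Y)<2^{k-1}$, skip. Otherwise, let
$$\mathcal M=\{M\subseteq Y:\nu(M)\ge2^{k-1}\}.$$
By superadditivity, no two members are separated. Choose the first listed $Z$ that satisfies Lemma 7 for $\mathcal M$. All resulting parts are $Z$-narrow, so any part larger than $|Y|/Q_k$ has $\nu<2^{k-1}$. The invariant is preserved. The choice of $Z$ does not depend on the random partition that follows it.

*Expectations.* Expose the selection in decreasing order of $k$. For each $k$, there are at most $k^2+1$ generations of cuts, because retaining $k$ divides the size by at least $n^{1/k^2}$.

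By Lemma 4, a generation multiplies the expected number of current nodes meeting $v$ by at most $1+\ell(v)/r_k$. It multiplies the expected sum of $\nu$ over the current nodes by at most $1+1/r_k$. Since
$$\sum_{k\ge1}(k^2+1)/r_k\le\varepsilon/2,$$
property 2 follows, and the expected sum of $\nu$ never exceeds $2\nu(E)$.

We cut $(Y,k)$ only when $\nu(Y)\ge2^{k-1}$. The expected purchase weight is therefore at most
$$\sum_{k\ge1}(k^2+1)\,\frac{2\nu(E)}{2^{k-1}}\,(k/\varepsilon)^{O(1)}=(1/\varepsilon)^{O(1)}\nu(E).\qquad∎$$

## 5. The approximation scheme

We first prove Theorem 1(b). Check directly whether weight zero suffices. Otherwise, guess the largest weight $W$ in an optimum and delete all heavier objects. Raise weights below $\varepsilon W/n$ to that value. This increases the optimum by a factor of at most $1+\varepsilon$. After scaling, all weights lie in $[1,2^J]$, where $J=\lceil\log(n/\varepsilon)\rceil$.

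Let $V_j=\{v:w(v)\le2^j\}$, so that $V_{-1}=\emptyset$. Independently for $j=0,\dots,J$, sample a menu $\mathcal T_j$ for the objects $V_j$, the elements $\bigcup V_j$, and the weights $w/2^j$. Write $\ell_j$ for the corresponding lengths.

For $-1\le j\le J$ and $v\in V_{j+1}$, define
$$c_j(v)=w(v)\prod_{i=j+1}^J(1+\varepsilon\ell_i(v)).$$
This cost anticipates the duplication of $v$ at later scales. Since $\sum_i\ell_i(v)\le\sum_{t\ge1}t^{-2}<2$, we have $c_j\le\exp(2\varepsilon)\,w$. Set
$$K=\lceil8\alpha\Gamma/\varepsilon\rceil .$$

### The algorithm

The *$j$-components* of an element set are its connected components when two of its elements are joined if they share an object of $V_j$. A **$j$-cell** is a $j$-component of $Y-F$, where $Y$ is a leaf of $\mathcal T_j$ and $F\subseteq V$ has size at most $K$. There are $n^{O(K)}$ cells.

For each element $e$, introduce a *waiver*: a singleton $\{e\}$ with cost zero and *loss* equal to the profit of $e$. Objects have loss zero. A *plan* for $T\subseteq E$ is a multiset of objects and waivers covering $T$. Costs and losses count multiplicities, and $+$ denotes multiset sum. The *restriction* $\Pi|_T$ keeps the members of $\Pi$ that meet $T$.

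We will store plans for each $j$-cell, using only waivers and objects of $V_j$. A **$j$-assembly** for an arbitrary set $T$ is obtained by choosing a selection in $\mathcal T_j$ and adding:

- its purchases, restricted to $T$;
- waivers for the elements of $T\setminus\bigcup V_j$;
- for every selected leaf $Y$ and every $j$-component $T'$ of $T\cap Y$, a stored plan of some $j$-cell containing $T'$, restricted to $T'$.

This is a plan for $T$. The unique $(-1)$-assembly waives all of $T$.

For any object costs and any $\lambda\le L$, a cheapest $j$-assembly of loss at most $\lambda$ can be found by dynamic programming over $\mathcal T_j$. Keep one value per loss bound. Minimize over options and stored plans, and combine children and components by the usual knapsack recurrence. A nonexistent plan has infinite cost.

For $j=0,\dots,J$, every $j$-cell $C$, and every $\lambda\in\{0,\dots,L\}$, the algorithm finds a $c_j$-cheapest plan of loss at most $\lambda$ of the form
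$$F+\bigl(\text{a }(j-1)\text{-assembly for }C-F\bigr),\qquad F\subseteq V_j,\quad|F|\le K. \tag{5}$$
If one exists, it is stored with repetitions removed.

Finally, output the objects of a $w$-cheapest $J$-assembly for $E$ of loss at most $L$. The expected time is $n^{O(K)}$ times a polynomial in the input length.

### The optimum determines good selections

Fix an optimum $O$ of the preprocessed instance, and put
$$X_j=O\setminus V_j,\qquad O_j=O\cap(V_j\setminus V_{j-1}),\qquad E_j=E-X_j .$$
Thus $E_J=E$ and $E_{j-1}=E_j-O_j$. The set $E_{-1}$ has profit at most $L$.

Fix $j\ge0$. A *witness* is a set $C\cup S\subseteq\bigcup V_j$ such that:

- $C\subseteq E_j$ is nonempty and has a single $j$-component;
- $S\subseteq E\setminus E_j$, and each element of $S$ lies in an object of $V_j$ that meets $C$;
- either **(i)** $C$ meets more than $K$ objects of $O_j$, or **(ii)** $S$ cannot be covered by at most $K$ objects of $X_j$.

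Let $\nu_j(Y)$ be the maximum number of witnesses in $Y$ that are pairwise separated with respect to $V_j$. This function is superadditive and at most $n$.

**Lemma 9.** $\nu_j(\bigcup V_j)\le2\alpha|X_{j-1}|/K$.

*Proof.* Take pairwise separated witnesses. Since $O_j\subseteq V_j$, at most $|O_j|/K$ have type (i).

Let $G$ be a $K_h$-minor-free support of $V_j\cup X_j$, and consider a witness of type (ii). No object of $X_j$ meets $C$, so $V_j(C)$ is connected in $G$. Let $I$ be the component containing it in $G[V_j(C\cup S)]$. The sets $I$ of different witnesses are disjoint.

Each $e\in S$ lies in an object of $V_j(C)$ and in an object of $X_j$. Join these by a path in $G$ through objects containing $e$. The first object of $X_j$ on this path is adjacent to $I$ and contains $e$. Thus the neighbours of $I$ in $X_j$ cover $S$, and there are more than $K$ of them.

Suppose there are $t$ witnesses of type (ii). Contracting their sets $I$ gives $Kt\le\alpha(t+|X_j|)$. As $K\ge2\alpha$, we get $t\le2\alpha|X_j|/K$. Finally, $|X_{j-1}|=|X_j|+|O_j|$. ∎

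Use the selection in $\mathcal T_j$ that Proposition 8 gives for $\nu_j$. Call the $j$-components of $Y\cap E_j$, over its leaves $Y$, the *true pieces* at level $j$.

**Every true piece is a $j$-cell that meets at most $K$ objects of $O_j$.** To see this, let $C$ be a true piece in $Y$. Let $S$ consist of the elements of $Y\setminus C$ that share an object of $V_j$ with $C$. Then $S\cap E_j=\emptyset$. Since $\nu_j(Y)=0$, neither (i) nor (ii) holds. In particular, some $F\subseteq X_j$ with $|F|\le K$ covers $S$. This family avoids $C$, so $C$ is a $j$-component of $Y-F$.

### Bounding the cost

We construct $j$-assemblies $\Pi_j$ for $E_j$, of loss at most $L$, that use these selections. Each $\Pi_j$ will depend only on $\mathcal T_0,\dots,\mathcal T_j$. Let $\Pi_{-1}$ waive $E_{-1}$.

Suppose that $\Pi_{j-1}$ has been constructed. We first show:

> For every $T\subseteq E_{j-1}$, some $(j-1)$-assembly for $T$ is a submultiset of $\Pi_{j-1}|_T$.

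This is clear for $j=0$. Otherwise, use the same selection as $\Pi_{j-1}$. In a selected leaf $Y$, every $(j-1)$-component of $T\cap Y$ lies in a true piece. Use the stored plan that $\Pi_{j-1}$ uses for that piece. Each member of this plan is a waiver or belongs to $V_{j-1}$, so it meets at most one $(j-1)$-component of $T\cap Y$. Hence no occurrence in $\Pi_{j-1}$ is used twice.

Now let $C$ be a true piece at level $j$, and let $F$ consist of the objects of $O_j$ meeting $C$. Then $|F|\le K$ and $C-F\subseteq E_{j-1}$. So one candidate in (5) is a submultiset of
$$(O_j+\Pi_{j-1})|_C .$$
Some stored plan for $C$ therefore has both $c_j$-cost and loss at most those of this multiset. Use these stored plans to form $\Pi_j$.

The loss does not increase. The true pieces are disjoint and waivers are singletons. The additional waivers, for $E_j\setminus\bigcup V_j$, already occur in $\Pi_{j-1}$ and meet no true piece.

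Each occurrence of an object $v$ in $O_j+\Pi_{j-1}$ is charged once for every true piece it meets. Since $v\in V_j$, it meets at most one true piece per selected leaf. The menu $\mathcal T_j$ is independent of $\Pi_{j-1}$. By Proposition 8, the expected charge is at most
$$c_j(v)(1+\varepsilon\ell_j(v))=c_{j-1}(v).$$
Adding the purchases and applying Lemma 9 gives
$$\mathbb E\,c_j(\Pi_j)\le\mathbb E\,c_{j-1}(\Pi_{j-1})+\exp(2\varepsilon)\Bigl(w(O_j)+\frac{2\alpha\Gamma}K\,2^j|X_{j-1}|\Bigr).$$

An object $v\in O$ belongs to $X_{j-1}$ only if $2^j<2w(v)$. Hence $\sum_j2^j|X_{j-1}|\le4w(O)$. Summing over $j$ and using $c_J=w$, we obtain
$$\mathbb E\,w(\Pi_J)\le\exp(2\varepsilon)\Bigl(1+\frac{8\alpha\Gamma}K\Bigr)w(O)\le(1+O(\varepsilon))\,w(O).$$

The output costs at most $w(\Pi_J)$. Apply Markov's inequality to its nonnegative excess over the optimum, and rescale $\varepsilon$. This proves Theorem 1(b).

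### The other objectives

Set cover is the case of unit profits and $L=0$. To allow a penalty for $e$, add the singleton object $\{e\}$ with that weight. In any support, attach it as a leaf to another object containing $e$, if there is one. The system remains $h$-supported. This proves (a).

For (c), we use partial enumeration, as in [19]. Delete objects exceeding the budget, and then elements that cannot be covered. The largest profit $p_{\max}$ is now at most the optimum. Round profits down to multiples of $\varepsilon p_{\max}/n$. This loses at most an $\varepsilon$ fraction and, after scaling, makes them polynomially bounded integers.

Order an optimum greedily by marginal profit, and guess its first $\lceil1/\varepsilon\rceil$ objects. Smaller optima are found by enumeration. Let $P_0$ be the profit these objects cover, and remove their elements. Every other optimal object now covers profit at most $\varepsilon P_0$. Delete all objects that cover more.

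Let $B'$ be the remaining budget, and guess the remaining optimal profit $P_1$. Part (b) finds a family of weight at most $(1+\varepsilon)B'$ that covers profit at least $P_1$. Assign each covered element to one of its objects, and sort the objects by decreasing assigned profit per unit weight. Keep the longest prefix that fits in $B'$.

This prefix, together with the next object if there is one, has profit at least $P_1/(1+\varepsilon)$. The total profit kept is therefore at least
$$P_0+P_1/(1+\varepsilon)-\varepsilon P_0\ge(1-\varepsilon)(P_0+P_1).$$
Rescaling $\varepsilon$ completes the proof of Theorem 1. ∎

## 6. Applications: proof of Theorem 2

**Non-piercing regions.** A family of connected regions is *non-piercing* if $A\setminus B$ is connected for all members $A,B$. Raman and Ray [3] prove the following. For non-piercing families $\mathcal A,\mathcal B$, there is a planar graph on $\mathcal B$ in which the members intersecting any given $A\in\mathcal A$ induce a connected subgraph. It is computable in time polynomial in the size of their arrangement, which we regard as part of the input. Either family may consist of points.

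Subfamilies remain non-piercing, so all systems in item 1 are 5-supported.

**Halfspaces in $\mathbb R^3$.** We reduce to polynomially many 5-supported instances, by a construction in the spirit of [1]. First enlarge the closed halfspaces slightly, preserving incidences, so that no input point lies on a boundary.

For hitting, guess a point $o$ of a nonempty optimum. Take it, and delete the halfspaces it hits. For covering, if the optimal halfspaces cover $\mathbb R^3$, then at most four of them do by Helly's theorem, and enumeration suffices. Otherwise, guess a cell of the arrangement outside their union. Choose $o$ in it and delete the halfspaces containing $o$.

Move $o$ to the origin. In both cases, objects and elements are now represented by vectors, with incidence given by $\langle v,e\rangle>1$. Perturb them into general position.

To build a support of $U$, add four tiny vectors that surround the origin and are incident with no element. Begin with the boundary triangulation of the convex hull. Its vertices in any halfspace induce a connected subgraph. We maintain that every unused vector lies in $\operatorname{conv}(0,t)$ for some current triangle $t$.

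If such a tetrahedron contains unused vectors, let $\phi$ be the linear functional equal to 1 on $t$. Choose the unused vector $v$ in it that maximizes $\phi$, and replace $t$ by three triangles at $v$. Any other unused vector in the tetrahedron has the form $av+bv_1+cv_2$, where $a,b,c\ge0$ and $v_1,v_2$ are vertices of $t$. The inequalities $a\phi(v)+b+c\le\phi(v)\le1$ give $a+b+c\le1$, so the invariant holds.

Every element incident with $v$ is incident with a vertex of $t$, because $v\in\operatorname{conv}(0,t)$. The graph therefore remains a planar support. At the end, delete the four added vectors.

**Terrains.** We adapt the construction of [20]. It uses the standard order property: if $a<b<c<d$ along the terrain, $a$ sees $c$, and $b$ sees $d$, then $a$ sees $d$.

Fix a guard set $U$, and place guards and target points on a line in terrain order. For each target $p$, let $\lambda(p)$ be the leftmost guard strictly to its left that sees it. If this guard exists, draw the arc $\lambda(p)p$ above the line. By the order property, these arcs do not cross.

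For each guard $v$ strictly below one of these arcs, take the innermost such arc $\lambda(x)x$ and add the arc $\lambda(x)v$. Choosing the innermost arc ensures that no crossings arise.

Suppose that $v$ sees $p$ and $\lambda(p)<v<p$. Then $x\le p$, so $\lambda(x)$ sees $p$, either trivially or by the order property. Thus every left guard of $p$ is connected to $\lambda(p)$ through guards that see $p$.

Repeat symmetrically below the line for right guards. A target that is itself in $U$ connects its two sides. Every other target has degree at most two, and we suppress or delete it. The result is a planar support.

**Minor-free metrics.** We use the standard Voronoi contraction (compare [12, 14]). Let objects and elements have centres and radii, with $v$ covering $e$ when their centres are at distance at most $r_v+r_e$. Represent $v$ by a new leaf attached to its centre by an edge of length $1+r_{\max}-r_v$. The objects covering $e$ are then exactly the leaves within some distance $t_e$ of its centre.

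Given $U$, assign every vertex that can reach $U$ to its nearest leaf of $U$, breaking ties by a fixed order. The cells are connected, and contracting them gives a $K_h$-minor-free graph on $U$. If $v$ covers $e$, every vertex on a shortest path from the centre of $e$ to $v$ is assigned to a leaf within distance $t_e$ of that centre. The contracted graph is therefore a support. This proves item 4.

**Facility location.** Let the facilities be the objects, weighted by opening cost. Consider a client with cost function $g$ and distinct finite facility distances $d_1<\dots<d_m$. Create $m$ elements, the $i$th covered by the facilities within distance $d_i$. Give it penalty $g(d_{i+1})-g(d_i)$ for $i<m$, and require the last one to be covered.

The penalties paid sum to the client's connection cost minus the nonnegative constant $g(d_1)$. The system is $h$-supported by the preceding construction, so Theorem 1(a) applies. ∎

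**Provenance of techniques.** The proof of Lemma 5 draws on Clarkson–Shor sampling [21], on iterative reweighting as in [22], and on the use of flows to produce minors in [23]. Halving the inherited purchase in Lemma 7 follows the usual method of controlling boundaries in tree decompositions.
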